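# Vizing's 2-factor conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vizing conjectured in 1965 that every edge-chromatic critical graph has a 2-factor. We disprove this for every maximum degree $\Delta\ge17$. For each such $\Delta$ we construct infinitely many simple $\Delta$-critical graphs of minimum degree $\Delta-1$ in which every 2-regular subgraph misses a fixed positive fraction of the vertices. The building blocks are Petersen graphs with added perfect matchings.

## 1. Introduction

A simple graph of maximum degree $\Delta$ is *$\Delta$-critical* if it is not $\Delta$-edge-colourable but all its proper subgraphs are. A *2-factor* is a spanning 2-regular subgraph.

**Conjecture** (Vizing [16]). *Every $\Delta$-critical graph has a 2-factor.*

For graphs of order $n$, the conjecture is known to hold in the following cases:

- for overfull graphs (Grünewald and Steffen [5]);
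- for $\Delta\ge 6n/7$ (Luo and Zhao [10]), and more generally for $\Delta\ge n/2$ (Chen and Shan [3]);
- for $\Delta\ge n/3$ and toughness at least $3/2$ (Kanno and Shan [7]);
- for large $n$ and $\Delta\ge2\lfloor (n-1)/8\rfloor$ (Chen, Folz and Shan [2], November 2026).

Bej and Steffen [1] give a survey and equivalent formulations. Among weaker statements, every critical graph has a path-factor (Klopp and Steffen [8]), and every $\Delta$-critical graph with at most $2\Delta-6$ vertices of degree 2 has an even factor (Steffen and Wolf [14]). To our knowledge, the conjecture had not been decided for any fixed $\Delta\ge3$.

**Theorem 1.** *For every $\Delta\ge17$ there are a constant $c>0$ and infinitely many simple $\Delta$-critical graphs $\Gamma$ of minimum degree $\Delta-1$ with the following property: every subgraph of $\Gamma$ of maximum degree at most 2 has at most $(1-c)|V(\Gamma)|$ edges. In particular, $\Gamma$ has no 2-factor.*

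**Method.** The main tool comes from Ma, Mattiolo, Steffen and Wolf [11], who build on Rizzi [13]. The Petersen graph remains uncolourable when any multiset of its perfect matchings is added. Pieces of these weighted Petersen graphs can therefore be spliced into other graphs to constrain their matchings, with the weights chosen to fit the splice. In [11] this is used to bound the number of disjoint perfect matchings in $r$-graphs.

We splice such pieces in a chain, shifting the weights by one at each step. The result is an inverter for $\Delta$ colours whose boundary colourings we determine exactly. Inverters, and the encoding of information by pairs of equally or unequally coloured edges, go back to the NP-completeness proofs of Holyer [6] and of Leven and Galil [9]. From the inverter we deduce that the boundary relations of gadgets are closed under union (Theorem 5).

This lets us build an uncolourable multigraph with many pieces, each attached only to its own vertex of degree 2 and to a small common set $S$. Every uncolourable subgraph contains all these vertices of degree 2. By parity, a 2-factor must send an edge from each piece to $S$, and $S$ is too small to receive all the required edges.

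## 2. An inverter from weighted Petersen graphs

Fix $\Delta\ge3$ and put $\Omega=\{1,\dots,\Delta\}$. Multigraphs are finite and loopless, and have maximum degree at most $\Delta$. A *colouring* is a proper edge-colouring with colours from $\Omega$.

For a vertex $x$ of $G$, an *$x$-colouring* assigns colours from $\Omega$ to all edges and is proper at every vertex except possibly $x$. It restricts to a colouring of $G-x$.

We write $+$ for symmetric difference and $\sqcup$ for disjoint union, and we identify a colour with its singleton. Let
$$\mathcal F=\{\emptyset\}\cup\{\text{2-element subsets of }\Omega\}.$$

A *gadget* is a multigraph in which some vertices of degree 1 are designated as *terminals*. The colour of a terminal is the colour of its edge. To *join* two terminals is to identify them and suppress the resulting vertex, so that their two edges become one.

A *port* is a pair of terminals, and distinct ports are disjoint. If its terminals have colours $a,b$, the port has *value* $a+b\in\mathcal F$. Thus a port is *empty* exactly when its two colours agree. We use the same letter for a terminal and its colour, and for a port and its value.

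Label the Petersen graph $P$ as a hexagon $h_0h_1\cdots h_5$ together with the edges
$$zh_0,\ zh_3,\quad xh_1,\ xh_4,\quad yh_2,\ yh_5,\quad wx,\ wy,\ wz.$$
It has the perfect matchings
$$M=\{xh_1,wy,zh_0,h_2h_3,h_4h_5\},\qquad M'=\{yh_2,wx,zh_3,h_0h_1,h_4h_5\}.$$
For $1\le k\le\Delta-2$, let $P_k$ be the $\Delta$-regular multigraph obtained from $P$ by adding $\Delta-2-k$ copies of $M$ and $k-1$ copies of $M'$.

The multigraph $P_k$ has no colouring (see [11, Lemma 2.2]). Indeed, $P$ has six perfect matchings, every edge lies in exactly two of them, and any two share an edge. Suppose that the $i$th is added $n_i$ times and underlies $n_i'$ colour classes. Then $n_i'+n_j'=n_i+n_j+1$ for all $i\ne j$. This forces $n_i'-n_i=1/2$, which is impossible.

Obtain a gadget $N_k$ from $P_k$ by deleting $x,y,w$ and letting every edge from these vertices to the other seven end in its own terminal. Its terminals are:

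- a set $A$ of $\Delta-1-k$ terminals at $h_1$, and a terminal $b$ at $h_4$;
- a set $C$ of $k$ terminals at $h_2$, and a terminal $d$ at $h_5$;
- a terminal $e$ at $z$.

**Lemma 2.** *An assignment of colours to the terminals of $N_k$, injective on $A$ and on $C$, extends to a colouring if and only if*
$$\Omega=(A+b)\sqcup(C+d)\sqcup\{e\}.\tag{1}$$

*Proof.* Consider a colouring. There are seven non-terminal vertices, all of degree $\Delta$, so each colour occurs on an odd number of terminals. That is,
$$(A+b)+(C+d)+e=\Omega.\tag{2}$$
Note that $|A|+|C|=\Delta-1$. If $b\in A$ and $d\in C$, the left side of (2) has at most $\Delta-2$ elements, a contradiction.

Suppose that $b\notin A$ and $d\notin C$. Restore $x,y,w$. Colour the $k$ edges $wx$ with $\Omega\setminus(A+b)$, and the $\Delta-1-k$ edges $wy$ with $\Omega\setminus(C+d)$. By (2), every colour occurs an odd number of times at $w$, hence exactly once. This colours $P_k$, a contradiction.

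So exactly one of $b\in A$ and $d\in C$ holds. The three sets in (2) then have total size $\Delta$, which gives (1).

Conversely, assume (1). Comparing sizes shows that exactly one of $b\in A$ and $d\in C$ holds. The automorphism $h_i\mapsto h_{3-i}$, $x\leftrightarrow y$ of $P$ exchanges $M$ and $M'$. After replacing $k$ by $\Delta-1-k$ if necessary, we may therefore assume that $b\in A$. Then
$$\Omega=(A\setminus\{b\})\sqcup C\sqcup\{d\}\sqcup\{e\}.$$
Choose $c\in C$ such that $b\in\{c,d,e\}$. Give the added copies of $M$ the colours of $A\setminus\{b\}$, and the added copies of $M'$ the colours of $C\setminus\{c\}$.

Rename $c,d,e$ as $1,2,3$. The remaining terminals at $h_1,h_4,h_2,h_5,z$ have colours $b,b,1,2,3$. The following table completes the colouring.

| $b$ | $h_0h_1$ | $h_1h_2$ | $h_2h_3$ | $h_3h_4$ | $h_4h_5$ | $h_5h_0$ | $zh_0$ | $zh_3$ |
|---|---|---|---|---|---|---|---|---|
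| 1 | 3 | 2 | 3 | 2 | 3 | 1 | 2 | 1 |
| 2 | 1 | 3 | 2 | 3 | 1 | 3 | 2 | 1 |
| 3 | 1 | 2 | 3 | 2 | 1 | 3 | 2 | 1 |

∎

**Lemma 3** (inverter). *There is a gadget with three ports $\alpha,\beta,\pi$ such that an assignment of colours to its six terminals extends to a colouring if and only if*
$$I(\alpha,\beta,\pi):\qquad \pi\ne\emptyset\quad\text{and}\quad(\alpha,\beta)\in\{(\pi,\emptyset),(\emptyset,\pi)\}.$$

*Proof.* Take $N_1,\dots,N_{\Delta-2}$, and call the terminals of $N_k$ $A_k,b_k,C_k,d_k,e_k$. For each $k<\Delta-2$, identify the $\Delta$ terminals of $A_k$ and $C_{k+1}$ into one vertex, and join $b_k$ to $d_{k+1}$. Identify $e_1,\dots,e_{\Delta-2}$ into one vertex and give it two new terminal edges, which form the port $\pi$. The port $\beta$ consists of $C_1$ and $d_1$. The port $\alpha$ consists of $A_{\Delta-2}$ and $b_{\Delta-2}$.

Given a colouring, put $D_k=C_k+d_k$ for $k\le\Delta-2$, and $D_{\Delta-1}=\Omega\setminus\alpha$. For $k<\Delta-2$ we have
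$$A_k=\Omega\setminus C_{k+1},\qquad b_k=d_{k+1}.\tag{3}$$
Hence $A_k+b_k=\Omega\setminus D_{k+1}$ for all $k\le \Delta-2$, and condition (1) for $N_k$ reads
$$D_{k+1}=D_k\sqcup\{e_k\}.\tag{4}$$
Thus $\Omega=\alpha\sqcup\beta\sqcup\{e_1,\dots,e_{\Delta-2}\}$. So the 2-set $\pi$ equals $\alpha\sqcup\beta$, which is the condition $I(\alpha,\beta,\pi)$.

Conversely, let terminal colours satisfying $I(\alpha,\beta,\pi)$ be given. List $\Omega\setminus\pi$ as $e_1,\dots,e_{\Delta-2}$, and put $D_k=\beta\cup\{e_1,\dots,e_{k-1}\}$. Then $|D_k|=k\pm1$ and $D_{\Delta-1}=\Omega\setminus\alpha$.

For $2\le k\le\Delta-2$, choose $d_k\in D_k$ if $|D_k|=k+1$, and $d_k\notin D_k$ otherwise. Then $C_k=D_k+d_k$ has size $k$. Define the remaining $A_k,b_k$ by (3). Since (4) holds, Lemma 2 colours every $N_k$. ∎

Take two inverters, and join their $\beta$-ports and their $\pi$-ports terminal by terminal. We call the result a *buffer*. By Lemma 3, an assignment of colours to its four terminals extends to a colouring exactly when its two ports have the same value.

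To *link* two ports is to join them to the two ports of a new buffer. **A link imposes equality of the two values and no other condition.** It creates no loop, because the four terminal edges of a buffer end at four distinct non-terminal vertices.

## 3. Realisable relations are closed under union

A gadget with $k$ ports *realises* the set of all tuples in $\mathcal F^k$ that occur as port values in its colourings. To *forget* a port is to regard its terminals as ordinary vertices.

By linking and forgetting, any system of realisable relations in which each variable occurs at most twice defines a realisable relation. Its coordinates may be any of the variables that occur once, and all other variables are existentially quantified.

Besides $I$, the following relations are realisable.

- The unary relation $\mathcal F$: take two disjoint edges, each with one terminal.
- $\alpha=\emptyset$: take one edge with both ends terminals.
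- $\alpha=\beta$: take a buffer.
- $\alpha=\pi\ne\emptyset$: this is $I(\alpha,\emptyset,\pi)$.
- $\alpha+\beta+\gamma=\emptyset$: take three disjoint edges and pair their ends cyclically. The triples $(a+b,b+c,c+a)$ are exactly the triples in $\mathcal F^3$ with empty sum.
- $\alpha\sim\alpha'$, meaning that both are empty or both are nonempty: take $I(\alpha,\beta,\pi)$ and $I(\alpha',\beta,\pi')$.

We need one more piece of a weighted Petersen graph. The *ring* has vertices $p_i,q_i$ for $i\in\{1,2,3,4\}$, with indices modulo 4. For each $i$ it has $\Delta-2$ parallel edges $p_iq_i$, one edge $q_ip_{i+1}$, a terminal $a_i$ at $p_i$, and a terminal $b_i$ at $q_i$.

Write $r_i$ for the colour of $q_ip_{i+1}$. Colours $a_i,b_i,r_i$ extend to a colouring of the ring exactly when
$$\{a_i,r_{i-1}\}=\{b_i,r_i\}\text{ is a 2-set for every }i.$$
Two solutions are
$$a=(1,2,1,2),\quad r=(1,2,1,2),\quad b=(2,1,2,1),\tag{5}$$
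$$a=(1,2,3,2),\quad r=(1,2,3,3),\quad b=(3,1,2,2).\tag{6}$$

**Lemma 4.** *If a colouring of the ring has $a_1=a_3$ and $a_2=a_4$, then $b_1=b_3$ and $b_2=b_4$.*

*Proof.* If $r_{i-1}=a_{i-1}$, then $r_i\ne a_{i+1}=r_{i-1}$, so $r_i=a_i$. Hence $r_i=a_i$ holds for all $i$ or for none. In the first case $b_i=a_{i-1}$ for all $i$. In the second case $b_i=a_i$ for all $i$. ∎

It follows that for every $k\ge1$ there is a realisable relation $\Phi_k(\sigma;\gamma_1,\dots,\gamma_k)$ with two properties:

- if $\sigma=\emptyset$, then every $\gamma_j=\emptyset$;
- $\Phi_k$ contains the all-empty tuple and every tuple with no empty coordinate.

For $\Phi_1$ take $\sim$. For $\Phi_2$, join $a_2$ to $a_4$ in the ring, use the ports $(a_1,a_3)$, $(b_1,b_3)$, $(b_2,b_4)$ in this order, and link each to a copy of $\sim$. The two properties follow from Lemma 4, (5) and (6). For $\Phi_{k+1}$, link the last port of $\Phi_k$ to the first port of $\Phi_2$.

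**Theorem 5.** *If $R_1,R_2\subseteq\mathcal F^k$ are realisable, then so is $R_1\cup R_2$.*

*Proof.* We may assume that both relations are nonempty. Suppose first that none of their tuples has an empty coordinate. Consider the following system, where $s\in\{1,2\}$ and $1\le j\le k$:
$$R_s(\pi^s_1,\dots,\pi^s_k),\qquad I(\alpha^s_j,\gamma^s_j,\pi^s_j),\qquad I(\alpha^1_j,\alpha^2_j,\xi_j),$$
$$\Phi_k(\sigma^s;\gamma^s_1,\dots,\gamma^s_k),\qquad I(\sigma^1,\sigma^2,\rho).$$
The variables $\xi_j$ and $\rho$ occur once, and all others occur twice. We claim that the relation defined on $\xi=(\xi_1,\dots,\xi_k)$ is $R_1\cup R_2$.

In any solution, $\sigma^s=\emptyset$ for some $s$. Then every $\gamma^s_j$ is empty, so $\alpha^s_j=\pi^s_j\ne\emptyset$, and so $\xi_j=\pi^s_j$. Thus $\xi\in R_s$.

Conversely, let $\xi\in R_1$; the other case is symmetric. Choose any $\zeta\in R_2$ and any nonempty $\rho\in\mathcal F$. A solution is given by
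$$\pi^1_j=\alpha^1_j=\xi_j,\qquad \pi^2_j=\gamma^2_j=\zeta_j,\qquad \gamma^1_j=\alpha^2_j=\sigma^1=\emptyset,\qquad\sigma^2=\rho.$$

In the general case, let $R_s^*$ consist of the tuples $(\xi_1,\xi_1',\dots,\xi_k,\xi_k')$ of nonempty values for which $(\xi_j+\xi_j')_j\in R_s$. These relations are realisable by the list above. By the first case, so is $R_1^*\cup R_2^*$. Since $\Delta\ge3$, every element of $\mathcal F$ is a sum of two 2-sets. Summing the coordinates of $R_1^*\cup R_2^*$ in pairs therefore realises $R_1\cup R_2$. ∎

## 4. Three more gadgets

From now on $\Delta\ge17$, and $m=2\Delta-1$.

### The cell

In the ring, join $a_1$ to $a_3$ and $a_2$ to $a_4$. Identify the terminals $b_1,b_3$ into a vertex $v$ of degree 2, and regard $b_2,b_4$ as ordinary vertices. Call this multigraph $Q$. By Lemma 4 it has no colouring, and by (5) it has a $v$-colouring $\varphi$.

Let $f_0,f_1,f_2,f_3$ be the edges of a path $v\,q_1\,p_2\,q_2\,b_2$ in $Q$. For $j=1,2,3$, modify the $j$th internal vertex of this path as follows.

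- Detach $f_{j-1}$ and $f_j$ from it, and let them end in two new terminals. These form a port $\pi_j$.
- Give it two new terminal edges in their place. These form a port $\pi_j'$.

The resulting gadget is the *cell*. Its *tail* consists of the four edges $f_0,\dots,f_3$, which are now pairwise disjoint. The tail meets the other edges only at $v$. Write $\pi=(\pi_1,\pi_2,\pi_3)$ and $\pi'=(\pi'_1,\pi'_2,\pi'_3)$. Put $\xi=(\xi_1,\xi_2,\xi_3)$, where $\xi_j$ is the 2-set $\{\varphi(f_{j-1}),\varphi(f_j)\}$.

**Lemma 6.**

1. *In every colouring of the cell, all $\pi_j'$ are nonempty and $\pi\ne\pi'$.*
2. *The cell has a $v$-colouring with $\pi=\pi'=\xi$.*
3. *The cell has a colouring with $\pi=\xi$, and a colouring with $\pi'=\xi$.*

*Proof.* The two edges of $\pi_j'$ share a vertex, so $\pi_j'\ne\emptyset$. If $\pi=\pi'$, then deleting the six new edges and reattaching the tail gives a colouring of $Q$. This proves part 1.

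Part 2 comes from $\varphi$. For part 3, start from part 2 and permute the colours outside the tail, or on the tail, so that the two edges at $v$ get different colours. ∎

### The bus

Take a 4-cycle whose edges have multiplicities $1,\Delta-1,1,\Delta-1$ in cyclic order. Cut each of its $2\Delta$ edges into two terminal edges, which form a port. This is the *bus*. It has four non-terminal vertices and $m+1$ ports.

**Lemma 7.**

1. *In every colouring of the bus, the port values sum to $\emptyset$.*
2. *The bus has a colouring with all ports empty.*
3. *For any two ports and any 2-set $\zeta\subseteq\Omega$, the bus has a colouring in which these two ports have value $\zeta$ and all others are empty.*

*Proof.* Every colour occurs on exactly four terminals, which gives part 1.

The uncut multigraph can be coloured by giving one colour to both single edges and the other $\Delta-1$ colours to each parallel class. This gives part 2.

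Any two of its edges lie on a common cycle $Z$ of length 2 or 4, and the colouring just described can be chosen so that $Z$ uses the two colours of $\zeta$. Cutting these two edges divides $Z$ into two paths. Exchange the two colours on one path, and then cut all the remaining edges. This gives part 3. ∎

### The counter

The *counter* has three non-terminal vertices $w,s,s'$. There are $\lfloor(\Delta-1)/2\rfloor$ edges $ws$ and $\lceil(\Delta-1)/2\rceil$ edges $ws'$. There are nine ports, each with one edge at $s$ and one at $s'$. Since $\Delta\ge17$, all degrees are at most $\Delta$.

**Lemma 8.**

1. *In every colouring of the counter, at most one port is empty.*
2. *Any prescribed port is empty in some colouring.*
3. *The counter has a $w$-colouring with all ports empty.*

*Proof.* The common colour of an empty port must be the unique colour missing at $w$. This colour occurs at most once at $s$, which gives part 1.

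For part 2, colour the edges at $w$ and use the missing colour on the prescribed port. Give the other eight terminal edges at $s$ distinct colours used on $ws'$, and the other eight at $s'$ distinct colours used on $ws$.

For part 3, give both edges of the $i$th port colour $i$, and colour each parallel class injectively from $\{10,\dots,\Delta\}$. ∎

## 5. An uncolourable multigraph

We use rows $i\in\{1,\dots,8\}$, columns $k\in\{1,\dots,m\}$, and indices $j\in\{1,2,3\}$. The symbols $\pi^{ik}$, $\pi'^{ik}$, $\delta^{ik}$ and $\varepsilon^i$ denote triples of ports, while $\sigma^{ik}$ and $\tau^k$ denote single ports. Take the following disjoint gadgets.

- For each $(i,k)$, a **cell** with ports $\pi^{ik},\pi'^{ik}$. Call its distinguished vertex $v^{ik}$.
- For each $(i,k)$, a **switch** with ports $\pi^{ik},\delta^{ik},\sigma^{ik}$, realising the union of the two relations
$$\textit{idle:}\quad\delta^{ik}=(\emptyset,\emptyset,\emptyset);\qquad\qquad\textit{active:}\quad\delta^{ik}=\pi^{ik}\ \text{ and }\ \sigma^{ik}=\emptyset.$$
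- For each $(i,j)$, a **bus** with ports $\varepsilon^i_j,\delta^{i1}_j,\dots,\delta^{im}_j$.
- For each $k$, a **counter** with ports $\tau^k,\sigma^{1k},\dots,\sigma^{8k}$. Write $w^k$ for its vertex $w$.
- One **controller**, whose ports are all the $\pi'^{ik}$, $\varepsilon^i$ and $\tau^k$, realising the union over all $(i,k)$ of the relations
$$\textit{state }(i,k):\qquad\varepsilon^i=\pi'^{ik}\ \text{ and }\ \tau^l=\emptyset\text{ for all }l\ne k.$$

In each displayed relation, the ports not mentioned are unrestricted. Each such relation is a product of equalities, relations $\alpha=\emptyset$ and copies of $\mathcal F$. So the switches and the controller exist by Theorem 5.

Every port name occurs in exactly two gadgets. Link each two ports with the same name, and call the resulting multigraph $G$.

**Lemma 9.** *$G$ has no colouring.*

*Proof.* Suppose it has one. The controller satisfies some state $(i,k)$.

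For $l\ne k$ we have $\tau^l=\emptyset$, so $\sigma^{il}\ne\emptyset$ by Lemma 8(1). Hence switch $(i,l)$ is idle. Applying Lemma 7(1) to the three buses of row $i$ gives
$$\delta^{ik}=\varepsilon^i=\pi'^{ik}.$$
The entries of this triple are nonempty by Lemma 6(1), so switch $(i,k)$ is active. Thus $\pi^{ik}=\delta^{ik}=\pi'^{ik}$, contrary to Lemma 6(1). ∎

**Lemma 10.** *$G$ has a $v^{ik}$-colouring for every $(i,k)$, and a $w^k$-colouring for every $k$.*

*Proof.* Fix a row $i$ and columns $k,k'$, possibly equal. We colour the gadgets so that linked ports have equal values.

*Cells.* If $k=k'$, give cell $(i,k)$ the $v^{ik}$-colouring of Lemma 6(2). If $k\ne k'$, colour cells $(i,k)$ and $(i,k')$ properly by Lemma 6(3). In either case we obtain $\pi^{ik}=\pi'^{ik'}=\xi$. Give every other cell any colouring.

*Buses.* By Lemma 7, colour the buses so that $\delta^{ik}=\varepsilon^i=\xi$ and all their other ports are empty.

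*Counters.* For $l\ne k$, colour counter $l$ with $\tau^l=\emptyset$. If $k=k'$, colour counter $k$ with $\sigma^{ik}=\emptyset$. If $k\ne k'$, give it the $w^k$-colouring of Lemma 8(3), so that $\sigma^{ik}=\tau^k=\emptyset$.

Every port name now has a value. These values make switch $(i,k)$ active and all other switches idle, and they satisfy state $(i,k')$ of the controller. So the assignment extends properly to the switches, the controller and all the links.

The result is a $v^{ik}$-colouring if $k=k'$, and a $w^k$-colouring if $k\ne k'$. ∎

Let $S$ consist of the non-terminal vertices of the 24 buses and the vertices $s,s'$ of the $m$ counters. Then
$$|S|=96+2m,$$
and all neighbours of each $w^k$ lie in $S$.

Let $L^{ik}\subseteq V(G)$ consist of the non-terminal vertices of switch $(i,k)$ and of the seven buffers at its ports, together with the vertex $b_2$ of cell $(i,k)$. These sets are pairwise disjoint. They avoid $S$ and all the vertices $v^{ik}$ and $w^k$.

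**Lemma 11.** *Exactly one edge joins $L^{ik}$ to $v^{ik}$. Every other edge leaving $L^{ik}$ ends in $S$.*

*Proof.* The four buffers for $\delta^{ik}$ and $\sigma^{ik}$ lead to bus vertices and to the vertices $s,s'$ of counter $k$. The three buffers for $\pi^{ik}$ are joined to the tail of the cell. The tail edges $f_1,f_2$ run between these buffers, $f_3$ ends at $b_2\in L^{ik}$, and $f_0$ ends at $v^{ik}$. ∎

## 6. Proof of Theorem 1

### Step 1: a minimal uncolourable multigraph

Split the vertex $v^{11}$ of $G$ into two terminals, obtaining a gadget $G^\circ$. By Lemma 9, its terminals have the same colour in every colouring. By Lemma 10 it has a colouring, and we can prescribe the common terminal colour by permuting colours.

Let $t\ge1$. Join $t$ copies of $G^\circ$ in series, and identify the two remaining terminals into a vertex of degree 2. The resulting multigraph $G_t$ has no colouring.

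Let $X$ consist, over all $t$ copies, of the vertices $w^k$ and the vertices $v^{ik}$ with $(i,k)\ne(1,1)$. We claim that $G_t-x$ is colourable for every $x\in X$. By Lemma 10, the copy containing $x$ has an $x$-colouring in which its first and second terminals have distinct colours $a$ and $b$. Colour the earlier copies with terminal colour $a$, and the later copies with terminal colour $b$. This proves the claim.

Let $H$ be a minimal uncolourable subgraph of $G_t$. By the claim, $X\subseteq V(H)$.

### Step 2: $H$ is far from having a 2-factor

The following count is an instance of the easy direction of Tutte's factor theorem [15].

Let $F\subseteq E(H)$. Put $\eta(x)=|d_F(x)-2|$ for $x\in V(H)$, and $\eta(x)=0$ for the other vertices of $G_t$. Extend $\eta$ additively to vertex sets. We show that
$$\eta(V(H))\ge5t.\tag{7}$$

Work in one copy of $G^\circ$, and write $e_F(U,S)$ for the number of edges of $F$ between $U$ and $S$. For $(i,k)\ne(1,1)$ we have
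$$e_F(L^{ik},S)+\eta(L^{ik}\cup\{v^{ik}\})\ge1.$$
To see this, suppose that the second term is zero. Since $v^{ik}\in V(H)$, both edges at $v^{ik}$ belong to $F$. Every vertex of $L^{ik}$ has $F$-degree 0 or 2, so an even number of edges of $F$ leave $L^{ik}$. By Lemma 11, at least one of them ends in $S$.

Since $w^k\in V(H)$ and all its neighbours lie in $S$, we also have
$$e_F(\{w^k\},S)+\eta(w^k)\ge2.$$

At most $2|S|+\eta(S)$ edges of $F$ meet $S$. Summing the two kinds of inequality, we find that this copy contributes at least
$$(8m-1)+2m-2(96+2m)=6m-193\ge5$$
to $\eta(V(H))$, because $m=2\Delta-1\ge33$. Summing over the $t$ copies gives (7).

### Step 3: passing to a simple critical graph

We apply Meredith's extension [12] at every vertex. It is known to preserve criticality [4], and we include a proof for completeness.

Replace each $x\in V(H)$ by a copy $K_x$ of $K_{\Delta,\Delta-1}$, with $\Delta$ *outer* and $\Delta-1$ *inner* vertices. Attach the edges of $H$ at $x$ to distinct outer vertices of $K_x$. The resulting graph $\Gamma$ is simple and has maximum degree $\Delta$. Its minimum degree is $\Delta-1$, since $H$ has vertices of degree less than $\Delta$.

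In a colouring of $K_x$, each outer vertex misses exactly one colour, and these $\Delta$ colours are distinct. By permuting colours, any assignment of distinct missing colours can be achieved. Hence $\Gamma$ is uncolourable, and $\Gamma-e$ is colourable for every $e\in E(H)$.

Now let $e\in E(K_x)$. Choose an edge $f=xx'$ of $H$, colour $H-f$, and give $f$ a colour missing at $x'$. Since $H$ is uncolourable, exactly one other edge at $x$ has the colour of $f$. Extend this assignment properly to every $K_y$ with $y\ne x$.

Rename the colours as the integers modulo $\Delta$, so that $f$ has colour 0 and colour 1 is absent at $x$. We can label the outer vertices of $K_x$ as $o_a$, $a\in\mathbb Z_\Delta$, so that $f$ is attached to $o_1$ and every other edge of $H$ at $x$ is attached to the $o_a$ for which $a$ is its colour.

Label the inner vertices as $z_b$, $b\in\mathbb Z_\Delta\setminus\{0\}$, and colour $o_az_b$ with the sum of $a$ and $b$ modulo $\Delta$. The only clash is in colour 0 at $o_1$. The edges of $K_x$ with colours 0 and 1 form the path
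$$o_1\,z_{-1}\,o_2\,z_{-2}\cdots o_{\Delta-1}\,z_1\,o_0.$$
This path meets every outer vertex, so we may choose the labelling of the inner vertices so that it contains $e$. Delete $e$, and exchange colours 0 and 1 on the part of the path containing $o_1$. The result is a colouring of $\Gamma-e$.

Thus $\Gamma$ is $\Delta$-critical.

### Step 4: conclusion

Let $F'\subseteq E(\Gamma)$ form a subgraph of maximum degree at most 2, and put $F=F'\cap E(H)$. For $x\in V(H)$,
$$d_F(x)=\sum_{u\text{ outer in }K_x}d_{F'}(u)-\sum_{u\text{ inner in }K_x}d_{F'}(u).$$
There is one more outer vertex than inner vertex, so
$$|d_F(x)-2|\le\sum_{u\in V(K_x)}\bigl(2-d_{F'}(u)\bigr).$$
Summing over $x$ and using (7) gives
$$2|V(\Gamma)|-2|F'|\ge5t.$$

Since $|V(\Gamma)|\le(2\Delta-1)\,t\,|V(G)|$, we obtain $|F'|\le(1-c)|V(\Gamma)|$ with
$$c=\frac{5}{2(2\Delta-1)|V(G)|}.$$
This constant depends only on $\Delta$. Finally, $|V(\Gamma)|\ge|X|\ge t$, so letting $t$ grow gives infinitely many graphs. This proves Theorem 1. ∎

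## 7. What remains open

We have not decided the conjecture for $3\le\Delta\le16$. Sections 2 and 3 hold for all $\Delta\ge3$, and the assumption $\Delta\ge17$ is used only for the counter and in the count of Step 2.

The 2-factor conjecture would have implied both Vizing's independence number conjecture and the even factor conjecture of Bej and Steffen [1]. Our construction does not settle either of these.
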